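# On the non-vanishing of quadratic L-functions over function fields of characteristic two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a global function field of characteristic two. We show that, among the quadratic extensions of $K$ of genus $m$, the proportion whose $L$-function vanishes at the central point is $O(m^{-1/100})$. This proves the density one form of Chowla's non-vanishing conjecture in characteristic two, the case left open by the work of Koymans, Pagano and Shusterman and of Shen.

## Introduction

The behavior of an $L$-function at the center of its critical strip carries a great deal of arithmetic information, and one does not expect a zero there without a reason. Chowla [3] conjectured that $L(1/2,\chi)\ne0$ for every primitive quadratic Dirichlet character $\chi$. In this direction Soundararajan [16] proved non-vanishing for at least $7/8$ of the characters $\chi_{8d}$ with $d$ odd and square-free.

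Over function fields the literal analog is false, since Li [10] found infinitely many quadratic characters of $\mathbb F_q(T)$ with a central zero for each odd $q$. The expectation is instead that such characters have density zero. For odd $q$, Bui and Florea [1] obtained non-vanishing for more than 94% of the characters, and Ellenberg, Li and Shusterman [4] obtained a proportion that tends to 1 with $q$. Recently Koymans, Pagano and Shusterman [9] proved density one for the imaginary quadratic characters of $\mathbb F_q(T)$ when $q\equiv1 \bmod 8$. Shen [14] then proved it for every global function field of odd characteristic.

This leaves characteristic two. The arguments of [9] and [14] use the 2-adic Tate module, tame inertia and quadratic residue symbols. In characteristic two the ramification is wild, and the eigenvalue $\sqrt q$ does not occur on the 2-adic Tate module at all. An ordinary curve has no central zero, so a partial result for $\mathbb F_q(T)$ follows from the proportion of ordinary hyperelliptic curves, which was determined by Sankar [13]. That proportion is positive but less than 1. We know of no earlier density one result for any field of characteristic two, and here we prove one for all of them. Some notation is needed to state it.

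Throughout, $K$ is a global function field of genus $g_K$ with field of constants $\mathbb F_q$, where $q=2^r$. Let $\mathcal Q(m)$ be the set of separable quadratic extensions $F\supset K$ with genus $m$ and field of constants $\mathbb F_q$. Thunder [20, Proposition 7] showed that
$$\#\mathcal Q(m)=c_Kq^{2m}+O(q^m)\tag{1}$$
for an explicit $c_K>0$. For $F\in\mathcal Q(m)$ we put $L(s,\chi_F)=\zeta_F(s)/\zeta_K(s)$, and we let $\nu(F)$ be the order of vanishing of this function at $s=1/2$.

**Theorem 1.** *Suppose $K$ is a global function field of characteristic two with field of constants $\mathbb F_q$. Then for all positive integers $m$*
$$\sum_{F\in\mathcal Q(m)}\nu(F)\ll q^{2m}m^{-1/100},$$
*where the implicit constant depends only on $K$.*

**Corollary 1.** *The proportion of $F\in\mathcal Q(m)$ with $L(1/2,\chi_F)=0$ is $O(m^{-1/100})$. Together with [14], this shows that over every global function field 100% of the quadratic $L$-functions, ordered by genus, are non-zero at the central point.*

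**Corollary 2.** *Suppose $q$ is an even power of 2. For $F=K(z)\in\mathcal Q(m)$ with $z^2+z=\omega$, let $\mathcal E_F$ be the quadratic twist $y^2+y=x^3+\omega$ of the supersingular elliptic curve $y^2+y=x^3$. Then the average rank of $\mathcal E_F(K)$ over $\mathcal Q(m)$ is $O(m^{-1/100})$.*

Exceptions do occur. If $\omega=\varphi^3$, where $\varphi\in K$ has a pole of odd order, then $(\varphi,0)$ is a point of infinite order on $\mathcal E_F$. As in [10], this gives infinitely many central zeros when $q$ is a square. We make no claim about a general point on the critical line.

The outer form of our argument is the one that Smith [15] introduced for Selmer groups and that was adapted to central values in [9]. One tests for a zero modulo higher and higher powers of 2, compares the members of a cube of twists by repeated use of the Cauchy–Schwarz inequality, and shows that a rank drops with positive probability at each step. We also use the observation of Shen [14] that a central zero has even order, so that only off-diagonal pairings need to be controlled.

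What must be supplied in characteristic two is the object to be tested and the source of cancellation. As in [20], we move an Artin–Schreier generator through Riemann–Roch spaces, on which the quadratic character depends additively. Using Witt vectors and a theorem of Köck [8] on weakly ramified extensions, we attach to such a family one small matrix over a group ring. Its specializations have corank $\nu(F)$. (The freeness behind this has a counterpart for unramified covers in the work of Cais and Ulmer [2].) The entries of the matrix are non-classical polynomials in the sense of Tao and Ziegler [18], and we compute the relevant top differences as sums of residues. These sums are non-degenerate because a function with non-zero differential is not a square.

Section 1 contains what we need about discriminants and differentials, including this non-degeneracy. In section 2 we express $\nu(F)$ in terms of Witt vectors, and in section 3 we construct the matrix. Section 4 contains the residue formula and the main estimates, Propositions 3–5. The results above are proved in section 5. The rest of this introduction gives further notation and a counting lemma.

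For a place $v$ we write $K_v$ for the completion, $\mathfrak o_v$ for its valuation ring, $\mathfrak p_v$ for the maximal ideal and $\kappa_v\subset\mathfrak o_v$ for the finite field representing the residue field. Divisors are denoted by capital German letters, and $L(\mathfrak A)$ is the Riemann–Roch space of $\mathfrak A$. For $\mathfrak D\ge0$ we put
$$\mathfrak D_1=\sum_{v\in\operatorname{Supp}(\mathfrak D)}v,\qquad \mathfrak D_2=\mathfrak D-\mathfrak D_1.$$
If $R$ is an $\mathbb F_2$-algebra, then $R^2$ is the additive group of its squares. The symbols $\mathbb E$ and $\mathbb P$ denote averages and proportions over finite sets. Logarithms are natural, and implicit constants depend only on $K$.

**Lemma 0.** *Let $\Omega(\mathfrak D;y,z)$ be the number of $v\in\operatorname{Supp}(\mathfrak D)$ with $y<\deg v\le z$. If $1\le y\le z\le n$, then, summing over effective divisors,*
$$\sum_{\deg\mathfrak D=n}2^{-\Omega(\mathfrak D;y,z)}\ll q^n(y/z)^{1/2},\qquad \sum_{\deg\mathfrak D=n}q^{(9/10)\deg\mathfrak D_2}\ll q^n.$$

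*Proof.* For the first bound we use a standard device (see [5, Chapter 0]). Put $\theta(\mathfrak D)=2^{-\Omega(\mathfrak D;y,z)}$. This function is multiplicative and does not increase when $\mathfrak D$ is enlarged. Write $n$ as the sum of $\deg v$ over all pairs $(v,j)$ with $j\ge1$ and $jv\le\mathfrak D$, and put $\mathfrak C=\mathfrak D-jv$. The prime number theorem for $K$ [12, Theorem 5.12] gives
$$n\sum_{\deg\mathfrak D=n}\theta(\mathfrak D)\ll q^n\sum_{\deg\mathfrak C\le n}\theta(\mathfrak C)q^{-\deg\mathfrak C}\le q^n\prod_{\deg v\le n}\Big(1+\frac{\theta(v)}{q^{\deg v}-1}\Big)\ll q^nn(y/z)^{1/2}.$$

If $\mathfrak D_2=\mathfrak C$, then $\mathfrak D\ge\mathfrak C+\mathfrak C_1$, and there are $O(q^{n-\deg\mathfrak C-\deg\mathfrak C_1})$ such $\mathfrak D$ of degree $n$. The second bound follows, since $\prod_v\big(1+\sum_{j\ge1}q^{-(1+j/10)\deg v}\big)$ converges. ∎

## 1. Discriminants and Differentials

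The following facts can be found in [17, Chapters III and IV]. A separable quadratic extension has the form $F=K(y)$ with $y^2+y=\omega$. The *generator* $\omega$ is determined up to adding an element $c^2+c$. The discriminant of $F$ is $2\mathfrak D$ for an effective divisor $\mathfrak D$, and $\deg\mathfrak D=m-2g_K+1$ if $F\in\mathcal Q(m)$. Suppose $e=\operatorname{ord}_v(\mathfrak D)>0$. Then the completion $F_v$ has a generator $\omega_v$ of order $1-2e$, and every differential $\eta$ of $K_v$ satisfies
$$\operatorname{ord}_{F_v}(\eta)=2\operatorname{ord}_v(\eta)+2e.\tag{2}$$

Let $\mathcal X(\mathfrak D)$ be the subgroup of $K/\{c^2+c\}$ formed by the classes whose discriminant is at most $2\mathfrak D$, including the trivial class. At a place $v$ with uniformizer $x$, such a class has a unique reduced polar part $\sum_{j=1}^{e}c_jx^{1-2j}$ with $c_j\in\kappa_v$. Only finitely many classes are everywhere unramified. Hence
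$$\#\mathcal X(\mathfrak D)\ll q^{\deg\mathfrak D}.\tag{3}$$

We write $\operatorname{res}_v(\eta)\in\mathbb F_2$ for the absolute trace of the residue of $\eta$ at $v$. In a separable extension we have $\sum_{w|v}\operatorname{res}_w(u\eta)=\operatorname{res}_v(\operatorname{Tr}(u)\eta)$ when $\eta$ comes from $K$. Serre duality will be used in two forms.

* Every $\mathbb F_2$-linear form on the adeles that vanishes on $K+\prod_v\mathfrak p_v^{\operatorname{ord}_v\mathfrak D}$ is $(u_v)\mapsto\sum_v\operatorname{res}_v(u_v\eta)$ for a unique differential $\eta$ with poles bounded by $\mathfrak D$.
* Suppose $\eta_v$ are local differentials, almost all zero, with $\sum_v\operatorname{res}_v(h\eta_v)=0$ for all $h\in L(\mathfrak A)$. Then some differential $\zeta$ of $K$ has $\operatorname{ord}_v(\zeta-\eta_v)\ge\operatorname{ord}_v(\mathfrak A)$ for all $v$.

In $K$ and in $K_v$, a function $f$ is a square exactly when $df=0$. Also $df/dx$ is always a square, so an exact differential never has a simple pole. If $\operatorname{ord}_v(df)\ge j-1$, then $f$ differs by a square in $K_v$ from an element of order at least $j$.

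A differential $\eta$ of $K$ is exact if $\operatorname{res}_v(u^2\eta)=0$ for all $u\in K_v$, at a single place $v$. Indeed, write $\eta=(\alpha^2+x\beta^2)\,dx$ with $x\in K$ a uniformizer at $v$. Then $\operatorname{res}_v(u^2\eta)=\operatorname{res}_v(u\beta\,dx)$, which forces $\beta=0$.

From now until the end of section 4 we fix a divisor $\mathfrak D>0$ and a place $v_0\in\operatorname{Supp}(\mathfrak D)$, and we set
$$\mathfrak B=\mathfrak D_2+(4g_K+1)v_0,\qquad S=\operatorname{Supp}(\mathfrak B),\qquad T=\operatorname{Supp}(\mathfrak D).$$
We also fix distinct places $v_1,\dots,v_\ell\in T\setminus S$, allowing $\ell=0$, and put
$$U_i=L(v_i-2\mathfrak B).$$
Every place in $T\setminus S$ occurs in $\mathfrak D$ with multiplicity one. A non-zero element of $U_i$ has a zero, so it has a pole, and this must be a simple pole at $v_i$.

**Lemma 1.** *There are at most $q^{g_K+2\deg\mathfrak D_2}$ exact differentials with poles bounded by $\mathfrak D$. Each of them is $df$ for some $f\in L(\mathfrak B)$.*

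*Proof.* Such a differential has no simple poles, so its poles are bounded by $2\mathfrak D_2$. The count follows from the Riemann–Roch Theorem.

If the differential is $df$, write $f=c_v^2+u_v$ in each $K_v$, with $\operatorname{ord}_v(u_v)\ge-\operatorname{ord}_v(\mathfrak D_2)$ and with almost all $c_v$ zero. The divisor $2g_Kv_0$ is non-special. So there is a $c\in K$ with $c-c_v\in\mathfrak o_v$ for $v\neq v_0$ and $\operatorname{ord}_{v_0}(c-c_{v_0})\ge-2g_K$. Then $f+c^2\in L(\mathfrak B)$. ∎

**Definition.** For $f,f^*\in L(\mathfrak B)$ let $\eta$ be the differential with
$$\eta^2=df^*\cdot d(f+f^*).$$
It exists because $df/dx$ and $df^*/dx$ are squares, and its poles are bounded by $2\mathfrak B$. Let $c_i\in\kappa_{v_i}$ be the square root of the value of $f$ at $v_i$. For $h\in K$ put
$$\Theta_{f,f^*}(h)=\sum_{i=1}^{\ell}\operatorname{res}_{v_i}(c_ih\eta).$$

**Lemma 2.** *Suppose that $df$ and $df^*$ are non-zero and distinct, and that*
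$$\deg v_1>4g_K+5\deg\mathfrak B+2\sum_{i=2}^{\ell}\deg v_i.\tag{4}$$
*Let $2\le k\le\ell$, and let $h_i\in U_i$ be non-zero for $2\le i\le k$. Then the linear form $h_1\mapsto\Theta_{f,f^*}(h_1h_2\cdots h_k)$ on $U_1$ is not zero.*

*Proof.* Put $h'=h_2\cdots h_k$ and suppose the form is zero. Apply duality with $\mathfrak A=v_1-2\mathfrak B$, with $\eta_{v_i}=c_ih'\eta$ for $1\le i\le\ell$, and with $\eta_v=0$ elsewhere. We get a differential $\zeta$ whose poles are bounded by $2\mathfrak B+v_2+\dots+v_k$, and which agrees with $c_1h'\eta$ modulo $\mathfrak p_{v_1}$.

The quadratic differential $\zeta^2+f\cdot(h'\eta)^2$ then vanishes at $v_1$, and its poles are bounded by $5\mathfrak B+2(v_2+\dots+v_k)$. A non-zero quadratic differential has degree $4g_K-4$, so this one is zero by (4). Since $h'\eta\ne0$, it follows that $f$ is a square. This contradicts $df\neq0$. ∎

## 2. Witt Vectors and the Central Zero

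Let $R$ be a reduced $\mathbb F_2$-algebra and $W(R)$ its ring of Witt vectors. The Frobenius $\mathsf F$ and the shift $\mathsf V$ satisfy $\mathsf{FV}=\mathsf{VF}=2$. We define
$$\mathcal H(R)=W(R)/(\mathsf F-\mathsf V)W(R).$$
Write $\lambda$ for the operator that $\mathsf V$, or equally $\mathsf F$, induces on this group. Then $\lambda^2=2$, so $\mathcal H(R)$ is a module over $\mathcal O=\mathbb Z_2[\lambda]$. This is a discrete valuation ring with uniformizer $\lambda$ and residue field $\mathbb F_2$. We write $[f]$ for the class of the Teichmüller representative of $f\in R$.

**Lemma 3.** *The map $\mathsf F-\mathsf V$ is injective on $W(R)$. The module $\mathcal H(R)$ is $\lambda$-adically complete and torsion-free, and $\mathcal H(R)/\lambda=R/R^2$. In $\mathcal H(R)/2$ every element has the form $[f]+\lambda[\rho]$, and*
$$[f+f']=[f]+[f']+\lambda[ff'],\qquad [f^2]=\lambda[f].\tag{5}$$

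*Proof.* On each quotient $\mathsf V^jW/\mathsf V^{j+1}W\cong R$ the map $\mathsf F-\mathsf V$ is squaring, which is injective. Hence $\mathsf F-\mathsf V$ is injective, and its image meets $\mathsf V^jW$ in $(\mathsf F-\mathsf V)\mathsf V^jW$. It follows that the image is closed, that $\lambda$ is injective on the quotient, and that $\mathcal H(R)/\lambda=R/R^2$. The formulas (5) come from the addition law for Witt vectors of length two and from $\mathsf F[f]=[f^2]$. ∎

Let $R_T$ be the ring of elements of $K$ that are integral outside $T$. We will work with the rings $R=R_T$, and $R=K_v$ or $\mathfrak o_v$ for $v\in T$. For a finite separable extension $E$ of $K$, let $R(E)$ be the integral closure of $R$ in $E$ in the first case, and in $K_v\otimes_KE$ in the other two. When an involution $\tau$ acts on a module, a superscript minus sign denotes the submodule on which $\tau=-1$.

**Proposition 1.** *Suppose $F$ is a separable quadratic extension of $K$ with field of constants $\mathbb F_q$ and involution $\tau$. After inverting 2, both the kernel and the cokernel of the difference map*
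$$\mathcal H(R_T(F))^-\oplus\bigoplus_{v\in T}\mathcal H(\mathfrak o_v(F))^-\longrightarrow\bigoplus_{v\in T}\mathcal H(K_v(F))^-$$
*have dimension $\nu(F)$ over $\mathbb Q_2(\lambda)$. Moreover, $\nu(F)$ is even.*

*Proof.* The function $q^{(g_F-g_K)s}L(s,\chi_F)$ is invariant under $s\mapsto1-s$, so $\nu(F)$ is even.

Let $C_F$ be the curve with function field $F$. Consider the same difference map with $W$ in place of $\mathcal H$, and without minus parts. Its kernel is $W(\mathbb F_q)$ and its cokernel is the Witt vector cohomology group $H^1(C_F,W)$. For Witt vectors of finite length this follows by induction from the adelic description of the cohomology of the structure sheaf. One may pass to the limit because those cohomology groups are finite.

Now invert 2 and take minus parts, which is an exact operation. The kernel disappears, and the cokernel becomes $M=H^1(C_F,W)^-\otimes\mathbb Q$. By Lemma 3 and the snake lemma, the groups in the proposition are the kernel and the cokernel of $\mathsf F-\mathsf V$ on $M$.

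The space $H^1(C_F,W)\otimes\mathbb Q$ is the part of the crystalline cohomology of $C_F$ with slopes less than 1 [6, II.3.5]. On that cohomology the linear map $\mathsf F^r$ has as eigenvalues the reciprocal roots of the numerator of $\zeta_F$ [7]. It is semisimple, since the Frobenius endomorphism of the Jacobian is semisimple [19]. The $\tau$-invariant part accounts for the numerator of $\zeta_K$. So $M$ is finite-dimensional, and $\mathsf F^r$ acts on it semisimply. Its eigenvalues are the reciprocal roots of $L(s,\chi_F)$, viewed as a polynomial in $q^{-s}$, that have 2-adic valuation less than $r$.

The space $M\otimes_{\mathbb Q_2}\overline{\mathbb Q}_2$ is a sum of $r$ pieces that $\mathsf F$ permutes cyclically. Hence the $\alpha$-eigenspace of $\mathsf F$ has dimension equal to the multiplicity of $\alpha^r$. For $\alpha=\pm\sqrt2$ this multiplicity is $\nu(F)$: if $r$ is even then $\alpha^r=\sqrt q$, and if $r$ is odd then $\pm\sqrt q$ are conjugate over $\mathbb Q$. Since $\mathsf F-\mathsf V=\mathsf F^{-1}(\mathsf F^2-2)$ on $M$, its kernel and cokernel have dimension $2\nu(F)$ over $\mathbb Q_2$. ∎

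## 3. A Matrix for a Family of Extensions

In this section and the next, $F$ is a fixed quadratic extension with discriminant $2\mathfrak D$, generator $\omega$ and involution $\tau$. Put
$$U=U_1\oplus\dots\oplus U_\ell\subset K.$$
For $h\in U$ let $F_h$ be the extension generated by $\omega+h$. It is ramified at $v_0$, so its field of constants is $\mathbb F_q$.

Let $E$ be the field generated over $K$ by roots $y_h$ of $y^2+y=h$ for all $h\in U$, and let $G=\operatorname{Gal}(E/K)$. Every non-zero $h\in U$ has a simple pole. Hence the formula $\gamma y_h=y_h+\langle h,\gamma\rangle$ defines a perfect pairing $U\times G\to\mathbb F_2$.

The extension $E/K$ is unramified outside $v_1,\dots,v_\ell$, and every place of $S$ splits completely in it. Since $F$ ramifies at $v_0$, the compositum $\tilde E=EF$ has Galois group $\tilde G=G\times\langle\tau\rangle$. Among our rings $R$, we call $\mathfrak o_v$ *exceptional* when $v\in S$.

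**Lemma 4.** *Suppose $R$ is not exceptional. Then $R(\tilde E)/R(\tilde E)^2$ is free over $\mathbb F_2[\tilde G]$. If $\Gamma\subseteq\tilde G$ has fixed field $E'$, then $\mathcal H(R(E'))/2$ maps isomorphically onto the $\Gamma$-invariants of $\mathcal H(R(\tilde E))/2$.*

*Proof.* If $R$ is $R_T$ or $K_v$, put $J=R(\tilde E)$. This is a Galois étale $R$-algebra, so it is projective over $R[\tilde G]$.

If $R=\mathfrak o_v$ with $v\in T\setminus S$, let $J$ be the Jacobson radical of $R(\tilde E)$. Every quadratic subextension of $\tilde E$ has a local generator at $v$ with at most a simple pole. So the second ramification groups above $v$ are trivial, that is, the extension is weakly ramified. Köck's theorem [8, Theorem 1.1] says that in a weakly ramified Galois extension of local fields, the maximal ideal is free over the group ring with coefficients in the valuation ring of the base. By induction from the decomposition group, $J$ is again projective over $R[\tilde G]$.

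In each case $J$ is therefore free over the local ring $\mathbb F_2[\tilde G]$. The cokernel of the squaring map $J\to J$ is $R(\tilde E)/R(\tilde E)^2$; in the last case this is because the residue fields are perfect. Free modules over $\mathbb F_2[\tilde G]$ are injective, so the squaring map splits. Its cokernel is thus free, and the $\Gamma$-invariants of the cokernel are $R(E')/R(E')^2$. The last assertion follows by applying this to the two graded pieces of $\mathcal H/2$. ∎

Put $\Lambda=\mathcal O[G]$. This is a local ring, and we denote its maximal ideal by $\mathfrak m$. Call a $\Lambda$-module *pro-free* if it is the $\lambda$-adic completion of a free module. Equivalently, it is complete and torsion-free over $\mathcal O$, and its reduction modulo $\lambda$ is free over $\mathbb F_2[G]$. In a pro-free module, any lift of a basis modulo $\mathfrak m$ is a topological basis. We set
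$$\mathcal M(R)=\mathcal H(R(\tilde E))^-.$$

Let $E'\subseteq E$ have Galois group $G'$ over $K$, and put $\Lambda'=(\mathcal O/2)[G']$. If $R$ is not exceptional, Lemmas 3 and 4 show that $\mathcal H(R(\tilde E))$ is pro-free over $\mathcal O[\tilde G]$. So $\mathcal M(R)$ is pro-free over $\Lambda$. Summing over $\operatorname{Gal}(E/E')$ gives an isomorphism
$$\mathcal M(R)\otimes_\Lambda\Lambda'\cong\mathcal H(R(E'))/2.\tag{6}$$
Indeed, on the free module $\mathcal O[\tilde G]$ this operation identifies $(1-\tau)\Lambda\otimes_\Lambda\Lambda'$ with the invariants of $\operatorname{Gal}(\tilde E/E')$ modulo 2, and Lemma 4 then applies.

Now let $v\in S$. The case $U=0$ of (6) identifies $\mathcal H(F_v)^-/2$ with $\mathcal H(K_v)/2$, viewed inside $\mathcal H(F_v)/2$. The module $\mathcal H(\mathfrak o_v(F))^-$ is complete and torsion-free. It injects into $\mathcal H(F_v)^-$ modulo each power of $\lambda$, because an integral element that is a square in $F_v$ is the square of an integral element. Let
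$$\mathcal L_v\subset\mathcal H(K_v)/2,\qquad\mathcal B_v\subset K_v/K_v^2$$
be its images modulo 2 and modulo $\lambda$.

Since $v$ splits completely in $E$, we have $\mathcal M(\mathfrak o_v)=\Lambda\otimes_{\mathcal O}\mathcal H(\mathfrak o_v(F))^-$. So this module is pro-free as well. Under (6) for $K_v$, the module $\mathcal M(\mathfrak o_v)\otimes_\Lambda\Lambda'$ becomes the sum of one copy of $\mathcal L_v$ for each place of $E'$ above $v$.

We need only rough information about these local conditions.

**Lemma 5.** *Let $v\in S$, and put $e=\operatorname{ord}_v(\mathfrak D)$ and $b=\operatorname{ord}_v(\mathfrak B)$, so that $1\le e\le b+1\le2b$.*

*i) The image of $\mathfrak p_v^e$ lies in $\mathcal B_v$. We have $\lambda[u]\in\mathcal L_v$ if $\operatorname{ord}_v(u)\ge2b$, and $[u]\in\mathcal L_v$ if $\operatorname{ord}_v(u)\ge3b$.*

*ii) If $f\in\mathcal B_v$, then $\operatorname{ord}_v(df)\ge-e$.*

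*iii) If $f\in\mathcal B_v$ and $\operatorname{ord}_v(f)\ge-b$, then $[f]+\lambda[\rho_v]\in\mathcal L_v$ for some $\rho_v\in K_v$ of order at least $-2b$.*

*Proof.* Let $y^2+y=\omega_v$, where $\operatorname{ord}_v(\omega_v)=1-2e$. If $\operatorname{ord}_v(u)\ge e$, then $uy$ is integral. By (5), the anti-invariant element $[uy]-[\tau(uy)]$ is congruent modulo 2 to $[u]+\lambda[u^2\omega_v]$, which therefore lies in $\mathcal L_v$. This gives the first two claims of i). The third follows from the second, since $6b+1-2e\ge2b$.

Next let $f\in\mathcal B_v$. Then $[f]+\lambda[\rho]\in\mathcal L_v$ for some $\rho\in K_v$. In $\mathcal H(F_v)/2$ this element equals $[u_0]+\lambda[u_1]$ with $u_0$ and $u_1$ integral. In particular $f=u_0+c^2$ for some $c\in F_v$. So $df$ is regular on $F_v$, and ii) follows from (2).

By (5) we have $[f]=[u_0]+\lambda[c+c^2u_0]$. Hence
$$d\rho=dc+c^2du_0+du_1.$$
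If $\operatorname{ord}_v(f)\ge-b$, then $\operatorname{ord}_{F_v}(c)\ge-b$, so $\operatorname{ord}_{F_v}(d\rho)\ge-2b$. By (2) we get $\operatorname{ord}_v(d\rho)\ge-b-e$. After changing $\rho$ by a square, its order is at least $1-b-e\ge-2b$. ∎

Consider the difference map of pro-free $\Lambda$-modules
$$\delta:\ \mathcal C^0=\mathcal M(R_T)\oplus\bigoplus_{v\in T}\mathcal M(\mathfrak o_v)\longrightarrow\mathcal C^1=\bigoplus_{v\in T}\mathcal M(K_v).$$
Put $\mathcal B_v=\mathfrak o_v/\mathfrak o_v^2$ for $v\in T\setminus S$. By (6) with $E'=K$, the reduction of $\delta$ modulo $\mathfrak m$ is
$$\bar\delta:\ R_T/R_T^2\oplus\bigoplus_{v\in T}\mathcal B_v\longrightarrow\bigoplus_{v\in T}K_v/K_v^2.$$

An element $\phi$ of the kernel of $\bar\delta$ is determined by its first component. By Lemma 5 ii), the differential of that component has poles bounded by $\mathfrak D$. So by Lemma 1 the component is represented by some $f_\phi\in L(\mathfrak B)$, and $\phi\mapsto df_\phi$ is injective.

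A linear form $\psi$ on the cokernel of $\bar\delta$ vanishes on $R_T$, on squares, and on $\mathfrak p_v^{\operatorname{ord}_v\mathfrak D}$ for $v\in T$. By strong approximation and duality, it is given by a differential with poles bounded by $\mathfrak D$, and this differential is exact. So there is an $f^*_\psi\in L(\mathfrak B)$ with
$$\psi\big((\rho_v)\big)=\sum_{v\in T}\operatorname{res}_v(\rho_v\,df^*_\psi).\tag{7}$$
In particular, the kernel and the cokernel of $\bar\delta$ are finite.

**Proposition 2.** *There are an integer $a\ge0$ with $2^a\le q^{g_K+2\deg\mathfrak D_2}$ and an $a\times a$ matrix $A=\sum_{\gamma\in G}\alpha_\gamma\gamma$ with entries in $\mathfrak m$ such that $\delta$ is the direct sum of $A:\Lambda^a\to\Lambda^a$ and an isomorphism. For every $h\in U$ the matrix*
$$A(h)=\sum_{\gamma\in G}(-1)^{\langle h,\gamma\rangle}\alpha_\gamma\in M_a(\mathcal O)$$
*has corank $\nu(F_h)$. In particular, $\nu(F)\le a\ll1+\deg\mathfrak D_2$.*

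*Proof.* Let $a$ and $a'$ be the dimensions of the kernel and the cokernel of $\bar\delta$. The bound for $a$ comes from Lemma 1.

Extend a basis of the kernel to a basis of $\mathcal C^0/\mathfrak m$, and lift it. This gives $\mathcal C^0=\Lambda^a\oplus\mathcal N$. The images of the basis vectors of $\mathcal N$, together with $a'$ further elements, form a basis of $\mathcal C^1$ modulo $\mathfrak m$. So $\mathcal C^1=\Lambda^{a'}\oplus\delta\mathcal N$, and $\delta$ is injective on $\mathcal N$. After changing the first $a$ basis vectors by elements of $\mathfrak m\mathcal N$, we have $\delta(\Lambda^a)\subseteq\mathfrak m\Lambda^{a'}$. Let $A$ be the matrix of this map.

Now invert 2 and take the part on which each $\gamma$ acts by $(-1)^{\langle h,\gamma\rangle}$, so that $A$ becomes $A(h)$. This character of $G$, together with $\tau\mapsto-1$, is the quadratic character of $\tilde G$ belonging to $F_h$. Let $\Gamma$ be its kernel. The $\Gamma$-invariants of $W(R(\tilde E))$ are $W(R(F_h))$, and taking isotypic parts is exact once 2 is inverted. So $\delta$ becomes the map of Proposition 1 for $F_h$. Hence the kernel and the cokernel of $A(h)$ both have rank $\nu(F_h)$, and $a=a'$. ∎

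We use this decomposition to identify $\mathbb F_2^a$ with the kernel of $\bar\delta$, and also with the dual of its cokernel. We abbreviate $\Theta_{f_\phi,f^*_\psi}$ to $\Theta_{\phi,\psi}$.

## 4. The Main Estimates

In this section we assume that $\ell\ge2$ and that every $U_i$ is non-zero. Let $2\le k\le\ell$, and put $\mathbf k=\{1,\dots,k\}$. For $\mathbf h=(h_1,\dots,h_k)\in U_1\times\dots\times U_k$ and $I\subseteq\mathbf k$ we set
$$h_I=\prod_{i\in I}h_i,\qquad A_I(\mathbf h)=\sum_{\gamma\in G}\alpha_\gamma\prod_{i\in I}\langle h_i,\gamma\rangle\in M_a(\mathcal O/2).$$
The matrix $A_I(\mathbf h)$ is multilinear in the $h_i$ with $i\in I$, and it does not depend on the others.

These matrices govern the differences of $A(h)$. Since $1-(-1)^{\langle h_i,\gamma\rangle}$ is $0$ or $2$, for every $u\in U$ we have
$$\sum_{I\subseteq\mathbf k}(-1)^{\#I}A\Big(u+\sum_{i\in I}h_i\Big)\equiv2^kA_{\mathbf k}(\mathbf h)\pmod{2^{k+1}}.\tag{8}$$
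Let $\mathcal R=\mathbb F_2[t_1,\dots,t_k]/(t_1^2,\dots,t_k^2)$, and write $t_I=\prod_{i\in I}t_i$.

**Proposition 3.** *We have $A_I(\mathbf h)=\lambda B_I(\mathbf h)$ with $B_I(\mathbf h)\in M_a(\mathbb F_2)$. Suppose all the $h_i$ are non-zero, and put $B=\sum_IB_I(\mathbf h)t_I$. Then each $\phi\in\mathbb F_2^a$ has a lift $\tilde\phi\in\mathcal R^a$, and each $\psi\in\mathbb F_2^a$ has a lift $\tilde\psi\in\mathcal R^a$, such that for all pairs $\phi,\psi$*
$$\tilde\psi^{\,\mathsf T}B\tilde\phi=\psi^{\mathsf T}B_\emptyset\phi+\sum_{I\neq\emptyset}\Theta_{\phi,\psi}(h_I)\,t_I.$$

*Proof.* By multilinearity it is enough to treat the case where all the $h_i$ are non-zero. Put $y_i=y_{h_i}$ and $E'=K(y_1,\dots,y_k)$. The Galois group $G'$ of $E'$ has generators $\gamma_1,\dots,\gamma_k$, where $\gamma_i$ moves only $y_i$. Putting $t_i=1+\gamma_i$ identifies $\mathbb F_2[G']$ with $\mathcal R$. An element $\gamma\in G$ maps to $\prod_i(1+\langle h_i,\gamma\rangle t_i)$. So the image of $A$ over $\Lambda'$ is $\sum_IA_I(\mathbf h)t_I$.

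By (6), the map $\delta$ over $\Lambda'$ is the difference map
$$\delta':\ \mathcal H(R_T(E'))/2\oplus\bigoplus_w\mathcal L_w\longrightarrow\bigoplus_w\mathcal H(E'_w)/2.$$
Here $w$ runs over the places of $E'$ above $T$. We have $\mathcal L_w=\mathcal L_v$ if $w$ lies above $v\in S$, and $\mathcal L_w=\mathcal H(\mathfrak o_w)/2$ otherwise. The further reduction to $\bar\delta$ is given by reducing modulo $\lambda$ and taking the trace from $E'$ to $K$.

Put $Y=y_1\cdots y_k$. Then $\operatorname{Tr}(Y^2)=1$. At a place $w$ above some $v_i$ with $i\le k$, the ramification index and the exponent of the different are both 2, and $\operatorname{ord}_w(Y)\ge-1$. At all other places $Y$ is integral.

Suppose $w$ lies above $v\in S$, and let $b=\operatorname{ord}_v(\mathfrak B)$. Each $y_i$ is congruent to 0 or 1 modulo $\mathfrak p_v^{2b}$, so
$$Y^2\equiv\epsilon_w\pmod{\mathfrak p_v^{4b}},\qquad\epsilon_w\in\{0,1\}.\tag{9}$$
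The same holds for each conjugate of $Y$. There is exactly one $w$ above $v$ with $\epsilon_w=1$, and at this place all the other conjugates of $Y$ vanish.

*The lift of $\phi$.* Write $f=f_\phi$. For each $w$ we find a $\rho_w\in E'_w$ with $[Y^2f]+\lambda[\rho_w]\in\mathcal L_w$.

If $w$ lies above $v\in S$, then (9) gives $Y^2f=\epsilon_wf+u$ with $\operatorname{ord}_v(u)\ge3b$. By (5) and Lemma 5 i), we have $[Y^2f]-\epsilon_w[f]\in\mathcal L_v$. So we may take $\rho_w=\epsilon_w\rho_v$, with $\rho_v$ as in Lemma 5 iii).

If $w$ lies above $v_i$ with $i\le k$, write $f=c_i^2+f_i$ with $f_i\in\mathfrak p_{v_i}$. Then $Y^2f=(c_iY)^2+Y^2f_i$, and $Y^2f_i$ is integral. By (5) we may take
$$\rho_w=c_iY+c_i^2Y^4f_i.$$

At the remaining places $Y^2f$ is integral, and we take $\rho_w=0$.

We have constructed an element $\xi$ with first component $[Y^2f]$ and with $\delta'\xi=\lambda\rho$, where $\rho=(\rho_w)$. Since $\operatorname{Tr}(Y^2f)=f$, this element reduces to $\phi$. Take its component in $(\Lambda')^a$. As $\phi$ varies these components generate $(\Lambda')^a$, and the image of $A$ sends each of them to a multiple of $\lambda$. This proves the first assertion.

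Let $\tilde\phi$ be the reduction of this component modulo $\lambda$. Then $\rho\in\bigoplus_wE'_w/(E'_w)^2$ has component $B\tilde\phi$ in $\mathcal R^a$.

*The lift of $\psi$.* Write $f^*=f^*_\psi$. For $\sigma\in\bigoplus_wE'_w/(E'_w)^2$ put
$$\Psi(\sigma)=\sum_{\gamma\in G'}\Big(\sum_w\operatorname{res}_w\big(\sigma_w(\gamma Y)^2df^*\big)\Big)\gamma\in\mathcal R.$$
This is well defined because $(\gamma Y)^2df^*$ is exact. It is $\mathcal R$-linear by the Galois invariance of residues. By (7) and $\operatorname{Tr}(Y^2)=1$, it reduces to $\psi$.

We claim that $\Psi$ vanishes on the image of $\delta'$ modulo $\lambda$. The differential $df^*$ is regular outside $S$. So by (2) and the remarks on $Y$ above, $(\gamma Y)^2df^*$ is regular at all places not above $S$. Hence $\Psi$ vanishes on $\mathfrak o_w$ for such places $w$. It vanishes on $R_T(E')$ by the residue theorem.

If $w$ lies above $v\in S$, then $\operatorname{ord}_v(df^*)\ge-2b$. By (9), we may therefore replace $(\gamma Y)^2$ by its value 0 or 1 at $w$ whenever $\operatorname{ord}_v(\sigma_w)\ge-2b$. This applies to suitable representatives of $\mathcal B_v$, by Lemma 5 ii). Since $\psi$ vanishes on $\mathcal B_v$, the claim follows.

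Thus $\Psi$ vanishes on the summand coming from $\delta\mathcal N$, and on $\mathcal R^a$ it is given by a lift $\tilde\psi$ of $\psi$. Consequently
$$\tilde\psi^{\,\mathsf T}B\tilde\phi=\Psi(\rho).$$

*The residues.* At the places above $S$ we may again replace $(\gamma Y)^2$ by its value, since $\operatorname{ord}_v(\rho_v)\ge-2b$. These places therefore contribute to $\Psi(\rho)$ only when $\gamma=1$. Their total contribution is a constant in $\mathbb F_2$.

Put $P_\gamma=\operatorname{Tr}\big(Y(\gamma Y)^2\big)$. We have $\operatorname{Tr}(y_i^3)=1+h_i$ and $\operatorname{Tr}\big(y_i(y_i+1)^2\big)=h_i$ in the quadratic extension $K(y_i)$. So
$$\sum_{\gamma\in G'}P_\gamma\,\gamma=\prod_{i=1}^k(1+h_i+h_i\gamma_i)=\sum_{I\subseteq\mathbf k}h_It_I.\tag{10}$$
In particular $P_\gamma$ has at most simple poles. Since $\gamma^2=1$, we also have $\operatorname{Tr}\big(Y^4(\gamma Y)^2\big)=\operatorname{Tr}\big(Y^2\cdot\gamma Y\big)^2=P_\gamma^2$. So the places above $v_i$, for $i\le k$, contribute
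$$\operatorname{res}_{v_i}\big((c_iP_\gamma+c_i^2P_\gamma^2f_i)\,df^*\big)\tag{11}$$
to the coefficient of $\gamma$.

Let $x$ be a uniformizer at $v_i$, and let $p$ be the coefficient of $x^{-1}$ in $P_\gamma$. Let $z$ and $z^*$ be the values of $df/dx$ and $df^*/dx$ at $v_i$. Then (11) is the absolute trace of $c_ipz^*+c_i^2p^2zz^*$. The absolute trace is unchanged by squaring, so (11) is also the absolute trace of
$$c_i^2p^2z^*(z+z^*).$$
This last element is the square of the residue of $c_iP_\gamma\eta$. Hence (11) equals $\operatorname{res}_{v_i}(c_iP_\gamma\eta)$.

For $i>k$ the differential $P_\gamma\eta$ is regular at $v_i$. Thus $\Psi(\rho)$ is a constant plus $\sum_\gamma\Theta_{\phi,\psi}(P_\gamma)\gamma$. Now apply (10) and the additivity of $\Theta_{\phi,\psi}$. The constant term is identified by setting all the $t_i$ equal to zero. ∎

We will use the box norm inequality of Gowers. Let $\Phi$ be a function of modulus one on $U_1\times\dots\times U_k$. Let $\theta_1,\dots,\theta_k$ be functions bounded by 1, with $\theta_i$ independent of the $i$th variable. Applying the Cauchy–Schwarz inequality once in each variable gives
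$$\big|\mathbb E\,\Phi\theta_1\cdots\theta_k\big|^{2^k}\le\mathbb E_{u,\mathbf h}\prod_{I\subseteq\mathbf k}\Phi\Big(u+\sum_{i\in I}h_i\Big)^{(-1)^{\#I}}.\tag{12}$$
Put
$$\varepsilon=\sum_{i=2}^\ell\frac1{\#U_i},\qquad\Delta=2^{2a^2}\varepsilon^{4^{-\ell}}.$$

**Proposition 4.** *Suppose that (4) holds and that $\varepsilon\le1$. Let $\phi,\psi\in\mathbb F_2^a$ be non-zero, with $B_\emptyset\phi=0$, $\psi^{\mathsf T}B_\emptyset=0$ and $df_\phi\ne df^*_\psi$. Let $\Xi$ be a character of the additive group $M_a(\mathcal O/\lambda^{2k+2})$ such that $\Xi(\lambda^{2k+1}X)=(-1)^{\psi^{\mathsf T}X\phi}$ for all $X$. Then*
$$\big|\mathbb E_{h\in U}\,\Xi(A(h))\big|\le\Delta.$$

*Proof.* Consider the multilinear form $\beta(\mathbf h)=\psi^{\mathsf T}B_{\mathbf k}(\mathbf h)\phi$. Let $\mathcal W$ be the set of $\mathbf h$ for which $\beta(\cdot,h_2,\dots,h_k)$ vanishes on all of $U_1$.

By (8) and Proposition 3, the $k$-fold difference of $A$ is congruent to $\lambda^{2k+1}B_{\mathbf k}(\mathbf h)$ modulo $\lambda^{2k+2}$. Apply (12) with the components in $U_{k+1},\dots,U_\ell$ fixed, and then average over these components. We get
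$$\big|\mathbb E_h\,\Xi(A(h))\big|^{2^k}\le\mathbb E\,(-1)^{\beta}=\mathbb P(\mathcal W).\tag{13}$$

Choose a basis of $\mathbb F_2^a$ containing $\psi$. Let $\mathcal Z$ be the set of $\mathbf h$ such that
$$B_I(\mathbf h)=0,\qquad\Theta_{\phi,\psi'}(h_I)=0$$
for all non-empty proper subsets $I$ of $\mathbf k$ and all $\psi'$ in this basis. So $\mathcal Z$ is the common zero set of at most $2^{k+1}a^2$ forms. Each of them is multilinear in a non-empty proper subset of the variables.

We claim that $\beta(\mathbf h)=\Theta_{\phi,\psi}(h_{\mathbf k})$ on $\mathcal Z$. Both sides are zero if some $h_i$ is zero. Otherwise, since $B_\emptyset\phi=0$, Proposition 3 gives
$$\tilde\psi'^{\,\mathsf T}B\tilde\phi=\Theta_{\phi,\psi'}(h_{\mathbf k})\,t_{\mathbf k}$$
for each $\psi'$ in the basis. The $\tilde\psi'$ form a basis of $\mathcal R^a$, so $B\tilde\phi\in t_{\mathbf k}\mathcal R^a$. Every $t_i$ annihilates $t_{\mathbf k}$, so $\tilde\psi^{\,\mathsf T}B\tilde\phi=\psi^{\mathsf T}B\tilde\phi$. Finally, $B=B_\emptyset+B_{\mathbf k}t_{\mathbf k}$ on $\mathcal Z$, and $\psi^{\mathsf T}B_\emptyset=0$. Hence $\psi^{\mathsf T}B\tilde\phi=\beta(\mathbf h)t_{\mathbf k}$, which proves the claim.

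Next we use the positive correlation of multilinear conditions (compare [11]). Consider sets with the property that, when all variables but one are fixed, the resulting slice is a subspace or is empty. The set $\mathcal W$ has this property. Imposing one of the equations of $\mathcal Z$ preserves the property. It also keeps at least half of the set, as one sees by slicing in a variable in which the equation is linear. Hence
$$\mathbb P(\mathcal W\cap\mathcal Z)\ge2^{-2^{k+1}a^2}\,\mathbb P(\mathcal W).$$

For fixed $h_2,\dots,h_k$, the sum of $(-1)^\beta$ over the slice of $\mathcal Z$ is non-negative. It equals the size of the slice when that slice lies in $\mathcal W$. Together with the claim, this gives
$$\mathbb P(\mathcal W\cap\mathcal Z)\le\mathbb E\,(-1)^\beta1_{\mathcal Z}=\mathbb E\,(-1)^{\Theta_{\phi,\psi}(h_{\mathbf k})}1_{\mathcal Z}.$$

The function $1_{\mathcal Z}$ is a product of functions that each omit a variable. So by (12), the $2^k$th power of the right side is at most $\mathbb E\,(-1)^{\Theta_{\phi,\psi}(h_{\mathbf k})}$. By Lemma 2, this average is the probability that one of $h_2,\dots,h_k$ is zero, which is at most $\varepsilon$. Therefore
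$$\mathbb P(\mathcal W)\le2^{2^{k+1}a^2}\varepsilon^{2^{-k}},$$
and the proposition follows from (13). ∎

**Proposition 5.** *Suppose that (4) holds and that $\varepsilon\le1$. Then the proportion of $h\in U$ with $\nu(F_h)>0$ is at most*
$$2^a\Big((3/4)^{\ell-1}+2^{(2\ell+3)a^2}\varepsilon^{4^{-\ell}}\Big).$$

*Proof.* For $X\in M_a(\mathcal O)$, let $d_N(X)$ be the number of diagonal entries in its Smith normal form that are divisible by $\lambda^N$. This number depends only on $X$ modulo $\lambda^N$. It is non-increasing in $N$, and it is at least the corank of $X$. Put $\mu(d)=2^d$ for $d\ge2$, put $\mu(0)=\mu(1)=0$, and set
$$\Sigma_k=\mathbb E_{h\in U}\,\mu\big(d_{2k+1}(A(h))\big).$$
If $\nu(F_h)>0$, then $A(h)$ has corank at least 2, by Propositions 1 and 2. So the proportion we want is at most $\Sigma_{\ell+1}$. Clearly $\Sigma_2\le2^a$.

Let $2\le k\le\ell$ and $N=2k+1$. Fix a value $X$ of $A(h)$ with $d=d_N(X)\ge2$. Let $U_X$ be the set of $h\in U$ with $A(h)\equiv X\bmod\lambda^N$.

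The vectors $x\in\mathcal O^a$ with $Xx\equiv0\bmod\lambda^N$ reduce modulo $\lambda$ to a subspace of dimension $d$. The same is true of the vectors $x^*$ with $x^{*\mathsf T}X\equiv0\bmod\lambda^N$. Choose such an $x^*$ with non-zero reduction $\psi$. There are at least three non-zero choices for the reduction $\phi$ of $x$, and $\phi\mapsto df_\phi$ is injective. So we may choose $x$ with $\phi\neq0$ and $df_\phi\ne df^*_\psi$. Since $X\equiv\lambda B_\emptyset\bmod2$, we have $B_\emptyset\phi=0$ and $\psi^{\mathsf T}B_\emptyset=0$.

For $h\in U_X$, the element $x^{*\mathsf T}A(h)x$ is divisible by $\lambda^N$. Let $\operatorname{sg}(h)$ be $1$ if it is divisible by $\lambda^{N+1}$, and $-1$ if not. Up to a fixed sign, the function $1_{U_X}(h)\operatorname{sg}(h)$ is the average of $\Xi(A(h)-X)$ over all the characters $\Xi$ in Proposition 4. Hence
$$\big|\mathbb E\,1_{U_X}\operatorname{sg}\big|\le\Delta.$$

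Suppose that $h\in U_X$ and $d_{N+1}(A(h))=d$. Change bases so that $A(h)$ is diagonal, with entries $\sigma_j$. If $\lambda^N\mid\sigma_j$, then $\lambda^{N+1}\mid\sigma_j$. If $\lambda^N\nmid\sigma_j$, then $\lambda^N\mid\sigma_jx_j$ and $\lambda\mid x^*_j$. So $\operatorname{sg}(h)=1$.

It follows that the $h\in U_X$ with $d_{N+2}(A(h))=d$ make up a proportion at most $\frac12\mathbb P(U_X)+\frac12\Delta$ of $U$. For every other $h\in U_X$ we have $\mu\big(d_{N+2}(A(h))\big)\le\mu(d)/2$. So $U_X$ contributes at most
$$\mu(d)\Big(\tfrac34\mathbb P(U_X)+\tfrac14\Delta\Big)$$
to $\Sigma_{k+1}$. The classes with $d\le1$ contribute nothing. There are at most $2^{Na^2}$ classes $X$ modulo $\lambda^N$, and therefore
$$\Sigma_{k+1}\le\tfrac34\Sigma_k+\tfrac14\,2^{a+(2\ell+1)a^2}\Delta.$$
Iterating from $k=2$ to $k=\ell$ completes the proof. ∎

## 5. Proofs of Theorem 1 and the Corollaries

*Proof of Theorem 1.* Put $n=m-2g_K+1$, which we may assume is large, and let $\ell=\lfloor(\log n)/12\rfloor$. Each $F\in\mathcal Q(m)$ has discriminant $2\mathfrak D$ with $\deg\mathfrak D=n$. Call an effective divisor $\mathfrak D$ of degree $n$ *good* if $\deg\mathfrak D_2\le\log n$ and its support contains

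* a place $v_0$ of degree at most $n^{1/8}$,
* a place $v_1$ of degree greater than $n^{3/4}$, and
* distinct places $v_2,\dots,v_\ell$ with degrees in $(n^{1/4},n^{1/2}]$.

By Lemma 0, the number of divisors that are not good is
$$\ll q^n\big(q^{-(9/10)\log n}+n^{-1/16}+n^{-1/8}+2^\ell n^{-1/8}\big)\ll q^nn^{-1/16}.$$
By (3), each $\mathfrak D$ belongs to $O(q^n)$ extensions, and by Proposition 2 each of these has $\nu(F)\ll1+\deg\mathfrak D_2$. The Cauchy–Schwarz inequality and the second part of Lemma 0 now show that the divisors that are not good contribute
$$\ll q^{2n}n^{-1/32}\tag{14}$$
to the sum in Theorem 1.

Suppose $\mathfrak D$ is good, and use the places $v_0,\dots,v_\ell$ above in sections 1–4. We have $\deg\mathfrak B\ll n^{1/8}$. So for large $n$ the places $v_1,\dots,v_\ell$ lie outside $S$, and (4) holds. By the Riemann–Roch Theorem,
$$\#U_i\ge q^{\deg v_i-2\deg\mathfrak B+1-g_K},$$
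so every $U_i$ is non-zero and $\varepsilon\le2^{-n^{1/4}/2}$. Also $a\ll\log n$ and $4^\ell\le n^{1/8}$. Therefore
$$2^{(2\ell+3)a^2}\varepsilon^{4^{-\ell}}\le2^{O(\log^3n)-n^{1/8}/2}\ll(3/4)^\ell.$$

The space $U$ embeds in $\mathcal X(\mathfrak D)$. Divide $\mathcal X(\mathfrak D)$ into cosets of $U$, and apply Proposition 5 to each coset that contains an extension with discriminant exactly $2\mathfrak D$. Using (3), we see that the number of $F$ with discriminant $2\mathfrak D$ and $\nu(F)>0$ is
$$\ll q^n\min\big\{1,\ q^{2\deg\mathfrak D_2}(3/4)^\ell\big\}\le q^n\,q^{(9/10)\deg\mathfrak D_2}(3/4)^{9\ell/20}.$$
Each such $F$ has $\nu(F)\ll\log n$. By Lemma 0, the good divisors contribute
$$\ll q^{2n}(3/4)^{9\ell/20}\log n\ll q^{2n}n^{-1/100},\tag{15}$$
because $(9/240)\log(4/3)>0.0107$. The bounds (14) and (15) together give Theorem 1. ∎

*Proof of Corollary 1.* The first assertion follows from Theorem 1 and (1). For fields of odd characteristic, the corresponding statement is [14, Theorem 1.1]. ∎

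*Proof of Corollary 2.* The curve $\mathcal E:y^2+y=x^3$ has three points over $\mathbb F_2$. So its Frobenius over $\mathbb F_q$ is the integer $\pi=(-2)^{r/2}=\pm\sqrt q$.

The rank of $\mathcal E_F(K)$ is the rank of $\mathcal E(F)$ minus the rank of $\mathcal E(K)$. These two ranks are those of the groups of homomorphisms from the corresponding Jacobians to $\mathcal E$. By Tate's theorem [19], their difference is twice the multiplicity of $\pi$ as a reciprocal root of $L(s,\chi_F)$.

If $\pi>0$, the rank is therefore $2\nu(F)$. If $\pi<0$, it is $2\nu(F')$, where $F'$ is generated by $\omega+c$ for a fixed $c\in\mathbb F_q$ of absolute trace one. This is because passing from $F$ to $F'$ changes the sign of every reciprocal root. The map $F\mapsto F'$ permutes $\mathcal Q(m)$. So in both cases the corollary follows from Theorem 1 and (1). ∎
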